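# The sharp Fatou theorem for symmetric spaces of higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a Riemannian symmetric space of noncompact type and rank $r$, we prove that the Poisson integral of every function in $L(\log L)^{r-1}$ converges admissibly almost everywhere. No larger Orlicz class has this property. The main step is a weak type $L(\log L)^{r-1}$ inequality for $r$-parameter maximal functions on nilpotent groups. The same method gives the sharp class $L\log L$ for triangle buildings.

## 1. Introduction

Let $X=G/K$, where $G$ is connected and semisimple with finite centre and $K$ is maximal compact. Let $P$ be a proper standard parabolic subgroup, with unipotent radical $N^+$ and split component $A$, and put $r=\dim A$. The main case is that of a minimal $P$, where $G/P$ is the Furstenberg boundary and $r=\operatorname{rank}X$. Let $\nu$ be the $K$-invariant probability measure on $G/P$. The Poisson integral of $f\in L^1(\nu)$ is
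$$\mathcal Pf(gK)=\int f(gb)\,d\nu(b).$$

Let $\alpha_1,\dots,\alpha_r$ be the simple roots of $A$. For $\lambda\in\mathbb R^r$ define $a_\lambda\in A$ by $\alpha_i(\log a_\lambda)=\lambda_i\log 2$. Following Korányi [K], a function $u$ on $X$ *converges admissibly* to $\ell$ at $gP$ if
$$u(ga_\lambda z)\to\ell\qquad\text{as }\min_i\lambda_i\to\infty,$$
uniformly for $z$ in compact subsets of $X$. This does not depend on the representative $g$, and it suffices to take $\lambda\in\mathbb Z^r$. The problem is to determine how much integrability of $f$ ensures that $\mathcal Pf$ converges admissibly to $f$ almost everywhere.

### Previous results

For $r=1$ the answer is $L^1$ (see [K, SW, Sj]). For a product of $r$ spaces of rank one it is $L(\log L)^{r-1}$, by the argument of Jessen, Marcinkiewicz and Zygmund [JMZ].

For general $X$, bounded functions were treated by Helgason and Korányi [HK] and by Knapp and Williamson [KW], and $L^p$ for large $p$ by Lindahl [L]. After further work of Stein [S2], Sjögren [Sj] proved admissible convergence for every $p>1$. An operator-valued version of this $L^p$ theory appears in [HWWX]. Sjögren's method composes $\dim G/P$ one-dimensional maximal operators. Near $L^1$ each composition costs a logarithm, so for $SL_n(\mathbb R)$ the resulting power of the logarithm is quadratic in $n$.

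For triangle buildings, the discrete analogues of $SL_3(\mathbb R)/SO(3)$, Steger and Trojan [ST] obtained weak type $L(\log L)^3$ and raised the question of the exact behaviour near $L^1$.

The commutative counterpart is Zygmund's problem on rectangles whose sides depend on $r$ parameters. Córdoba [Co] settled the case of sides $(s,t,\phi(s,t))$. Martikainen [M], following Rey [R], recently settled the case of one dependent side for every $r$. These theorems concern products of cubes, and their proofs use commuting coordinate filtrations. The boundary of an irreducible symmetric space has no such product structure, and in general it has many dependent side lengths.

### New results

Put $\Phi_r(t)=t\log^{r-1}(e+t)$. This function is convex and doubling.

**Theorem A.**

1. If $\int\Phi_r(|f|)\,d\nu<\infty$, then $\mathcal Pf$ converges admissibly to $f$ almost everywhere.
2. Let $r\ge2$, and let $\Psi\ge0$ be nondecreasing with $\Psi(t)=o(\Phi_r(t))$ as $t\to\infty$. There is $0\le f\in L^1(\nu)$ with $\int\Psi(f)\,d\nu<\infty$ such that, at almost every boundary point, $\mathcal Pf$ has no finite admissible limit.

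For example, the sharp class for $SL_n(\mathbb R)/SO(n)$ is $L(\log L)^{n-2}$. To my knowledge, the sharp class on the Furstenberg boundary was not known for any irreducible space of rank at least two.

Call a simply connected nilpotent Lie group $N$ *$r$-stratified* if its Lie algebra has a grading
$$\mathfrak n=\bigoplus_{w\in\mathbb N^r\setminus\{0\}}\mathfrak n_w,\qquad[\mathfrak n_w,\mathfrak n_{w'}]\subset\mathfrak n_{w+w'},$$
such that $\mathfrak n_{e_1},\dots,\mathfrak n_{e_r}$ are nonzero and generate $\mathfrak n$. Let $\delta_\lambda$ be the automorphism acting by $2^{-w\cdot\lambda}$ on $\mathfrak n_w$. For a compact neighbourhood $B$ of the identity, set
$$\mathcal A_\lambda f(x)=\frac1{|B|}\int_B f(x\,\delta_\lambda u)\,du,\qquad Mf=\sup_{\lambda\in\mathbb Z^r}\mathcal A_\lambda|f|.$$
Changing $B$, or allowing $\lambda\in\mathbb R^r$, gives a pointwise comparable operator.

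**Theorem B.** On every $r$-stratified group,
$$|\{Mf>t\}|\le C\int_N\Phi_r(|f|/t)\qquad(t>0).$$

**Theorem C.** The maximal function of [ST] on the boundary of a thick, locally finite triangle building satisfies the same inequality with $r=2$. The power of the logarithm is sharp.

### Method

Our argument loosely resembles the scheme that Petit [P], following Brossard and Mouton, used for the local Fatou theorem on hyperbolic graphs. There one fixes a good boundary set and proves a scale-invariant estimate for the probability of landing outside it. One then passes to a conditioned process, and so controls the function on the sawtooth region over the good set (see [P, Lemma 6.4 and Corollary 6.5]).

Here the good set is where an iterate of just $r$ one-parameter maximal functions is small. The sawtooth consists of the boxes in which this set has density close to one. The walk takes one step along each of $r$ generating subgroups, and conditioning means weighting by $f$.

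In higher rank the conditioned escape estimate can fail. The new point is that it holds at scale $\lambda$ unless one of $r$ martingales grows exponentially from scale $\lambda_i$ (Lemma 5). This happens at only about $\log f$ scales (Lemma 2). At each such scale one parameter is frozen, so we can use induction on $r$.

## 2. Preliminaries

Let $N$ be $r$-stratified, $d=\dim N$ and $\mathbf 1=(1,\dots,1)$. Implicit constants depend only on the group and on fixed auxiliary choices.

Let $|x|$ be a Carnot–Carathéodory norm for $\bigoplus_i\mathfrak n_{e_i}$. It is symmetric and subadditive, and $|\delta_{t\mathbf 1}x|=2^{-t}|x|$. Put $B(\rho)=\{|x|\le\rho\}$ and take $B=B(1)$.

Fix also a left-invariant Riemannian distance $\varrho$ with $\varrho(e,x)\le|x|$. Write $Z^{[\rho]}$ for the open $\rho$-neighbourhood of $Z$ with respect to $\varrho$. Right translations by elements of a compact set are uniformly Lipschitz for $\varrho$.

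### An $L^2$ bound

Choose a basis $X_1,\dots,X_d$ of $\mathfrak n$ consisting of homogeneous vectors, ordered by total degree. The map $\gamma(t)=\exp(t_1X_1)\cdots\exp(t_dX_d)$ is polynomial with polynomial inverse. It carries Lebesgue measure to Haar measure and diagonalises the $\delta_\lambda$.

For a cube $I\subset\mathbb R^d$ with centre $t^0$ and side $\ell$, put
$$M^If(x)=\sup_{\lambda\in\mathbb Z^r}\frac1{|I|}\int_I|f(x\,\delta_\lambda\gamma(t))|\,dt.$$
For an interval $J$ with centre $b$ and length $\ell$, the operator $g\mapsto\sup_{k\in\mathbb Z}\ell^{-1}\int_J|g(\cdot+2^kt)|\,dt$ has norm $O(\log(2+|b|/\ell))$ on $L^2(\mathbb R)$; see [Sj] or [S3, II.5.10]. As in [Sj], $M^I$ is dominated by a composition of $d$ such operators, acting along the cosets of the groups $\exp\mathbb RX_l$. Hence
$$\|M^I\|_{2\to2}\lesssim\log^d(2+|t^0|/\ell).\tag{1}$$
In particular, $M$ is bounded on $L^2(N)$.

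### The generating subgroups

Let $\mathfrak h_i=\bigoplus_{k\ge1}\mathfrak n_{ke_i}$, and let $\mathfrak n^i$ be the ideal spanned by the remaining $\mathfrak n_w$. The corresponding groups satisfy $N=N^iH_i=H_iN^i$. In either order, Haar measure is the product of the Haar measures. On $H_i$ we have $\delta_\lambda=\delta_{\lambda_i\mathbf 1}$.

Let $M_if(x)$ be the supremum over $k\in\mathbb Z$ of the averages of $h\mapsto|f(xh)|$ over $H_i\cap B(2^k)$. By the Hardy–Littlewood theorem on each coset, $M_i$ has weak type $(1,1)$. It is also a contraction on $L^\infty$, so $|\{M_ig>2t\}|\lesssim t^{-1}\int_{|g|>t}|g|$. Integrating this gives
$$\int_{M_ig>2t}\Phi_l(M_ig)\le C_{t,l}\int_{|g|>t}\Phi_{l+1}(|g|).$$
Iteration yields the inequality of [JMZ]:
$$|\{M_r\cdots M_1f>t\}|\le C_t\int\Phi_r(|f|).\tag{2}$$

**Lemma 1 (freezing a parameter).** Let $r\ge2$, and assume Theorem B for $r-1$. Then, uniformly in $i$ and $k\in\mathbb Z$,
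$$\Big|\Big\{\sup_{\lambda:\,\lambda_i=k}\mathcal A_\lambda|g|>t\Big\}\Big|\lesssim\int\Phi_{r-1}(|g|/t).$$

*Proof.* Grade $\mathfrak n^i$ by deleting the $i$th coordinate of $w$. The sum of its pieces of total degree one is stable under $\operatorname{ad}\mathfrak h_i$, and so is the subalgebra $\mathfrak m$ that they generate. Thus $\mathfrak h_i+\mathfrak m$ is a subalgebra containing every $\mathfrak n_{e_j}$. It follows that $\mathfrak m=\mathfrak n^i$, so $N^i$ is $(r-1)$-stratified.

By dilation we may assume $k=0$. Then the relevant $\delta_\lambda$ fix $H_i$ pointwise. Choose compact identity neighbourhoods $B'\subset N^i$ and $B''\subset H_i$ with $B\subset B'B''$. Let $\bar g(x)$ be the average of $|g(xh)|$ over $h\in B''$. Then
$$\mathcal A_\lambda|g|(x)\lesssim\int_{B'}\bar g(x\,\delta_\lambda n)\,dn.$$
Apply the hypothesis on each coset of $N^i$ and integrate over the cosets. Finally, use Jensen's inequality to replace $\bar g$ by $|g|$. ∎

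### Filtrations

By [C2, HyK], after reindexing, $H_i$ has nested Borel partitions into "cubes" of generation $k\in\mathbb Z$ such that
$$\operatorname{diam}Q<2^{-k},\qquad |Q|_{H_i}\gtrsim|H_i\cap B(2^{-k})|_{H_i}.\tag{3}$$
The diameter refers to the distance $|h^{-1}h'|$. Transport these partitions to the cosets $nH_i$, $n\in N^i$, by left translation. Let $E^i_kf(y)$ be the average of $f$ over the generation-$k$ cube of $yH_i$ that contains $y$. For each $i$, the $E^i_k$ are the conditional expectations of an increasing filtration on $N$.

## 3. There are few singular scales

**Lemma 2.** Let $(E_k)_{k\in\mathbb Z}$ be the conditional expectations of an increasing filtration of $\sigma$-finite $\sigma$-algebras. Let $0\le f\in L^1$ and $\varepsilon>0$. Put $F_k=1+E_kf$ and
$$D_k=\{F_{k+j}>2^{\varepsilon j}F_k\text{ for some }j\ge1\},\qquad\mathcal N=\sum_k\chi_{D_k}.$$
Then for $r\ge2$,
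$$\int\Phi_{r-1}(f)\,\mathcal N\le C_{\varepsilon,r}\int\Phi_r(f).$$

*Proof.* Put $b_k=(\log_2(F_{k+1}/F_k)-\varepsilon/2)_+$. At a point of $D_k$ there is an interval $[k,k+j)$ over which the sum of the $b_l$ exceeds $\varepsilon j/2$. Any finite set of such $k$ is covered by disjoint intervals of this kind, chosen greedily from the left. Therefore
$$\mathcal N\le\frac2\varepsilon\sum_kb_k.$$

There is $c=c(\varepsilon)>0$ such that
$$\sqrt x\,\exp\big(c(\log_2x-\varepsilon/2)_+\big)\le\frac{1+x}2\qquad(x>0).$$
Indeed, $(1+x)/(2\sqrt x)=\cosh(\frac12\log x)$, and $\log\cosh u\gtrsim u$ when $u>0$ is bounded away from zero. Taking $x=F_{k+1}/F_k$ gives
$$E_k\big(\sqrt{F_{k+1}}\,e^{cb_k}\big)\le\sqrt{F_k}.$$
So $\sqrt{F_k}\exp(c\sum_{k_0\le l<k}b_l)-1$, for $k\ge k_0$, is a nonnegative supermartingale. Its initial integral is at most $\frac12\int f$.

Put $F=1+f$ and $c'=c\varepsilon/2$. Since $E_k\sqrt F\le\sqrt{F_k}$, monotone convergence gives
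$$\int\big(\sqrt F\,e^{c'\mathcal N}-1\big)\le\tfrac12\int f.\tag{4}$$
Where $e^{c'\mathcal N}\le F$, we have $\Phi_{r-1}(f)\mathcal N\lesssim\Phi_r(f)$. Elsewhere $\mathcal N\ge1$ and $\log(e+f)\lesssim\mathcal N$, so
$$\Phi_{r-1}(f)\mathcal N\lesssim\sqrt F\,e^{c'\mathcal N/2}\mathcal N^{r-1}\lesssim\sqrt F\,e^{c'\mathcal N}-1.$$
Now apply (4). ∎

## 4. The escape estimate

Choose a smooth symmetric probability density $\psi_i$ on $H_i$ that is positive on $H_i\cap B(3)$ and supported in $B(4)$. Put
$$T_ig(x)=\int_{H_i}g(xh)\psi_i(h)\,dh,\qquad T=T_1\cdots T_r,\qquad S=TT^*.$$
Each $T_i$ is a self-adjoint contraction on $L^2(N)$. Fix an integer $k_*$ with $2^{k_*}\ge4r+1$, and put $B^*=B(2^{k_*})$. Then $T\chi_{B^*}=1$ on $B$.

Let $\varphi$ be a smooth compactly supported probability density on $\mathfrak n$. For $j\ge0$ put $\varphi_j(u)=2^{jd}\varphi(2^j\log u)$ and $R_jg(x)=\int g(xu)\varphi_j(u)\,du$. Then
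$$\|R_jg\|_\infty\lesssim2^{jd}\|g\|_1,\qquad\operatorname{Lip}_\varrho(R_jg)\lesssim2^j\|g\|_\infty.\tag{5}$$

The next lemma is a standard smoothing principle of Christ [C1] and Ricci and Stein [RS]. We include its proof.

**Lemma 3.** There are an integer $n_0\ge1$ and $\theta,s\in(0,1)$ such that
$$\sup_xS^{n_0}\chi_Z(x)\lesssim|Z|^\theta\quad\text{for all Borel }Z,\qquad\|(\mathrm{Id}-R_j)T\|_{2\to2}\lesssim2^{-sj}.$$

*Proof.* We have $S^{n_0}g(x)=\int g(xu)\,d\kappa(u)$. Here $\kappa$ is the image of a smooth compactly supported probability density under the multiplication map $\Pi$ from a product of $2rn_0$ of the groups $H_i$ to $N$. This map is polynomial in exponential coordinates.

The $H_i$ generate $N$, so the images of these maps exhaust $N$ as $n_0\to\infty$. Choose $n_0$ to be a power of two for which the image has positive measure. By Sard's theorem, some $d\times d$ minor $J$ of $D\Pi$ is a nonzero polynomial.

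For $0<t<1$, split the density by a smooth cutoff in $J/t$. The part supported in $\{|J|\le2t\}$ has mass $O(t^\sigma)$ for some $\sigma>0$. On $\{|J|\ge t\}$, Cramer's rule lifts the coordinate vector fields of $\mathfrak n$ to vector fields whose coefficients are polynomials divided by $J$. After $d+2$ integrations by parts, the image of the second part has Fourier transform $O(t^{-b}(1+|\xi|)^{-d-2})$ for some $b>0$. It therefore has a density of $C^1$ norm $O(t^{-b})$, supported in a fixed compact set. Consequently
$$\kappa(Z)\lesssim t^\sigma+t^{-b}|Z|,\qquad\|\kappa-\varphi_j*\kappa\|_{TV}\lesssim t^\sigma+t^{-b}2^{-j}.$$

Optimising in $t$ gives the first assertion. With $Q=\mathrm{Id}-R_j$, it also shows that $\|QS^{n_0}\|$ decays exponentially in $j$. The second assertion follows from
$$\|QT\|^2=\|QSQ^*\|\le2\|QS\|,\qquad\|QS^l\|^2\le2\|QS^{2l}\|.\qquad∎$$

**From now on $\varepsilon=\theta s/4$.** For a bounded Borel function $f\ge0$ of compact support, let $D^i_k$ be the sets of Lemma 2 for the filtration $(E^i_k)_k$. In the rest of this section we assume that
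$$\int_{B^*}f\le|B^*|,\tag{6}$$
and we put
$$\Gamma=B\setminus\bigcup_iD^i_0,\qquad d\mu=f\chi_\Gamma\,dx.$$
The constants below depend on the cubes only through (3).

The next lemma says that $\mu$ has almost full dimension. Its proof uses Christ's method of refinements [C3].

**Lemma 4.** There is $C_1$ such that, for all Borel $Z\subset\Gamma$ and $j\ge0$,
$$\mu(Z)\lesssim2^{\varepsilon j}\,\big|Z^{[C_12^{-j}]}\big|^\theta.$$

*Proof.* We may assume $\mu(Z)>0$. Fix $i$. For a coset $\Lambda=yH_i$ with $y\in B$, put $\omega(\Lambda)=\int_{\Lambda\cap B(2)}(1+f)$, which is positive. By (6), the integral of $\omega$ over these cosets is $O(1)$.

Suppose that a generation-$j$ cube $Q\subset\Lambda$ contains a point $z\in Z$. Since $z\notin D_0^i$, the average of $f$ over $Q$ is at most
$$2^{\varepsilon j}(1+E^i_0f(z))\lesssim2^{\varepsilon j}\omega(\Lambda).$$
Also $Q\subset Z^{[2^{-j}]}$ and $y^{-1}Q\subset H_i\cap B(3)$, where $\psi_i$ is bounded below. Summing over these cubes gives
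$$\int_{Z\cap\Lambda}f\lesssim2^{\varepsilon j}\,\omega(\Lambda)\,T_i\chi_{Z^{[2^{-j}]}}(y).$$

Remove from $Z$ the cosets on which the left side is less than $c\mu(Z)\omega(\Lambda)$. If $c$ is a small constant, the remaining set $Z'$ satisfies
$$\mu(Z')\ge\mu(Z)/2,\qquad T_i\chi_{Z^{[2^{-j}]}}\gtrsim2^{-\varepsilon j}\mu(Z)\ \text{ on }Z'.$$

Write $S^{n_0}=T_{i_L}\cdots T_{i_1}$, and apply this step successively in the directions $i_1,\dots,i_L$. We obtain nonempty sets $Z=Z_0\supset\dots\supset Z_L$ and a number $a\asymp2^{-\varepsilon j}\mu(Z)$ such that $T_{i_l}\chi_{Z_{l-1}^{[2^{-j}]}}\ge a$ on $Z_l$. Right translations by elements of $B(4)$ are uniformly Lipschitz. So for every $\rho>0$,
$$T_{i_l}\chi_{Z_{l-1}^{[C\rho+2^{-j}]}}\ge a\,\chi_{Z_l^{[\rho]}}.$$

Compose these inequalities, starting with $\rho=2^{-j}$ at $l=L$. For a suitable $C_1$ this gives $S^{n_0}\chi_{Z^{[C_12^{-j}]}}\ge a^L$ on $Z_L$. Lemma 3 then yields $a\lesssim|Z^{[C_12^{-j}]}|^{\theta/L}$.

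The integer $L=2rn_0$ is independent of $\theta$ and $\varepsilon$, and the argument so far is valid for every $\varepsilon>0$. We rename $\theta/L$ as $\theta$, and it is this final value that is meant in the statement and in the choice $\varepsilon=\theta s/4$. ∎

The quantity $T\chi_W(y)$ is the probability that the $r$-step walk started at $y$ lands in $W$.

**Lemma 5 (escape estimate).** There is $\eta>0$, independent of $f$, such that every Borel set $W\subset B^*$ with $|W|\le\eta$ satisfies
$$\mu\{T\chi_W>\tfrac12\}\le|B|/4.$$

*Proof.* Assume $\eta\le1$. Put $v=T\chi_W$ and $v_j=(R_{j+1}-R_j)v$. Lemma 3 and (5) give
$$\|v_j\|_2\lesssim2^{-sj},\qquad\operatorname{Lip}_\varrho(v_j)\lesssim2^j.$$

Let $Z_j=\{y\in\Gamma:|v_j(y)|>2^{-sj/2}\}$. For $j$ larger than a fixed constant, $|v_j|>\frac122^{-sj/2}$ on $Z_j^{[C_12^{-2j}]}$. By Chebyshev's inequality this neighbourhood has measure $O(2^{-sj})$. Lemma 4, with $2j$ in place of $j$, gives
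$$\mu(Z_j)\lesssim2^{2\varepsilon j-\theta sj}=2^{-\theta sj/2}.$$

We can therefore choose $j_0$, independently of $f$ and $W$, such that
$$\sum_{j\ge j_0}\mu(Z_j)\le|B|/4,\qquad\sum_{j\ge j_0}2^{-sj/2}\le\tfrac14.$$
By (5), we can then choose $\eta$ so that $R_{j_0}v\le\frac14$. Since $v=R_{j_0}v+\sum_{j\ge j_0}v_j$ almost everywhere, $v\le\frac12$ almost everywhere on $\Gamma\setminus\bigcup_{j\ge j_0}Z_j$. ∎

## 5. Proof of Theorem B

For $r=1$ this is the Hardy–Littlewood theorem on a homogeneous group. Let $r\ge2$, and assume the theorem for $r-1$. By homogeneity and monotone convergence, we may take $t=1$ and $f\ge0$ bounded, Borel and compactly supported.

For a small constant $c_0$, chosen below, define
$$W=\{M_r\cdots M_1f>c_0\},\qquad\Omega=\bigcup_{i=1}^r\bigcup_{k\in\mathbb Z}\Big\{\sup_{\lambda:\,\lambda_i=k}\mathcal A_\lambda(f\chi_{D^i_k})>\frac1{2r}\Big\}.$$
By (2), $|W|\lesssim\int\Phi_r(f)$. By Lemmas 1 and 2,
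$$|\Omega|\lesssim\sum_i\sum_k\int_{D^i_k}\Phi_{r-1}(f)\lesssim\int\Phi_r(f).$$
Since $M$ is bounded on $L^2$, it suffices to prove that
$$\{Mf>1\}\subset\Omega\cup\{M\chi_W>\eta/|B^*|\}.\tag{7}$$

Let $Mf(x)>1$ and $x\notin\Omega$. For each $\lambda$, we have $\mathcal A_{\lambda-k\mathbf 1}f(x)\to0$ as $k\to\infty$. Hence there is $\lambda\in\mathbb Z^r$ with
$$\mathcal A_\lambda f(x)>1,\qquad\mathcal A_{\lambda-k_*\mathbf 1}f(x)\le1.$$

Pull everything back by the map $y\mapsto x\,\delta_\lambda y$. This operation commutes with the $M_i$. It turns the cubes of generation $\lambda_i+j$ in direction $i$ into cubes satisfying (3) at generation $j$. The pullback $\tilde f$ satisfies (6), and $D^i_{\lambda_i}$ becomes the set $D^i_0$ for $\tilde f$. Since $x\notin\Omega$, the measure $\mu$ associated with $\tilde f$ has mass at least $|B|/2$.

Let $\widetilde W$ be the pullback of $W$, intersected with $B^*$, and suppose that $|\widetilde W|\le\eta$. By Lemma 5, $T\chi_{B^*\setminus\widetilde W}\ge\frac12$ on a set of $\mu$-measure at least $|B|/4$. Since $T^*\tilde f\lesssim M_r\cdots M_1\tilde f$,
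$$\frac{|B|}8\le\int\tilde f\;T\chi_{B^*\setminus\widetilde W}=\int_{B^*\setminus\widetilde W}T^*\tilde f\le Cc_0|B^*|.$$
This is impossible if $c_0$ is small enough. Thus $|\widetilde W|>\eta$, which means that $\mathcal A_{\lambda-k_*\mathbf 1}\chi_W(x)>\eta/|B^*|$. This proves (7). ∎

## 6. Proof of Theorem A

### The Poisson kernel

We use the following standard facts (see [Kn, Chapters VII–VIII] and [Sj]).

- Let $N$ be the unipotent radical opposite to $N^+$, and let $\mathfrak n_w$ be the weight space of $-\sum w_i\alpha_i$. Then $N$ is $r$-stratified, and $\delta_\lambda m=a_\lambda ma_\lambda^{-1}$.
- The map $m\mapsto mP$ identifies $N$ with an open subset of full measure in $G/P$.
- In this chart $d\nu=p(m)\,dm$, where $p(m)=c\|m\xi\|^{-1}$. Here $\xi$ is a unit vector spanning $\bigwedge^d\mathfrak n^+\subset\bigwedge^d\mathfrak g$, the action is the adjoint one, and the inner product comes from the Killing form and the Cartan involution.

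Decompose $m\xi=\xi+\sum_{k\ge1}\xi_k(m)$ in the orthogonal eigenspaces of $a_{\mathbf 1}$. Each $\xi_k$ is a polynomial, homogeneous of degree $k$ under the dilations $\delta_{t\mathbf 1}$. If they all vanish at $m$, then $m$ normalises $\mathfrak n^+$, so $m\in P\cap N=\{e\}$. Thus $p^{-2}$ is a polynomial with a positive lower bound, and by homogeneity $\|m\xi\|\gtrsim|m|$.

If $mP=kP$ with $k\in K$, then $|\langle k\xi,\xi\rangle|=\|m\xi\|^{-1}$. The function $k\mapsto\langle k\xi,\xi\rangle$ is real analytic and not identically zero on the compact connected group $K$. The set where its modulus is below $t$ therefore has measure $O(t^\beta)$, for some $\beta>0$. Hence
$$\nu\{|m|>R\}\lesssim R^{-\beta}.\tag{8}$$

**Proposition 6.** The operator
$$\mathcal Mf(x)=\sup_{\lambda\in\mathbb Z^r}\int_N|f(x\,\delta_\lambda m)|\,p(m)\,dm$$
satisfies $|\{\mathcal Mf>t\}|\lesssim\int_N\Phi_r(|f|/t)\,dx$.

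*Proof.* Let $f\ge0$ and put $\mathcal I=\int\Phi_r(f)$. Since $p^{-2}$ is a polynomial with a positive lower bound, there is an integer $D\ge1$ such that $p(mu)\asymp p(m)$ whenever $j\ge1$, $|m|\le2^j$ and $|u|\le2^{-Dj}$.

Using a maximal separated set, cover the shell $\{2^{j-1}<|m|\le2^j\}$ by balls $B_{jl}=m_{jl}B(2^{-Dj})$ that have bounded overlap and are centred in the shell. For $j=1$, cover all of $B(2)$. There are at most $2^{D'j}$ balls for each $j$, where $D'$ is a constant. Put
$$\omega_{jl}=\nu(B_{jl}),\qquad g_{jl}(x)=\sup_\lambda\frac1{|B_{jl}|}\int_{B_{jl}}f(x\,\delta_\lambda m)\,dm.$$
Then $\mathcal Mf\lesssim\sum\omega_{jl}g_{jl}$. By (8), $\sum_l\omega_{jl}\lesssim2^{-\beta j}$.

Suppose that the average defining $g_{jl}(x)$ exceeds $t$ for some $\lambda$. For every $m\in B_{jl}$ we have $B_{jl}\subset mB(2^{1-Dj})$, so $Mf(x\,\delta_\lambda m)>ct$. Moreover, because the group law is polynomial, $B_{jl}$ contains $\gamma(I)$ for a cube $I$ with $\log(2+|t^0|/\ell)\lesssim j$. It follows that $M^I\chi_{\{Mf>ct\}}(x)=1$. By (1) and Theorem B,
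$$|\{g_{jl}>t\}|\lesssim j^{2d}\,\mathcal I/t\qquad(t\ge1).$$

We sum these estimates as in [SW]. Put $\tau_j=2^{(D'+1)j}$. The union of the sets $\{g_{jl}>\tau_j\}$ has measure $\lesssim\sum_jj^{2d}2^{-j}\mathcal I\lesssim\mathcal I$. Outside this union,
$$\mathcal Mf\lesssim1+\sum_{j,l}\omega_{jl}\,g_{jl}\,\chi_{\{1<g_{jl}\le\tau_j\}}.$$
The last sum has integral $\lesssim\sum_j2^{-\beta j}j^{2d+1}\mathcal I\lesssim\mathcal I$. So $|\{\mathcal Mf>C\}|\lesssim\mathcal I$ for a suitable constant $C$, and homogeneity finishes the proof. ∎

### Convergence

Finitely many charts $kNP/P$, $k\in K$, cover $G/P$, and each has full measure. By a partition of unity and $K$-equivariance, we may assume that $f$ has compact support in $N$. Then $\int_N\Phi_r(|f|)\,dx<\infty$.

For $z=gK$ put $\nu_z=g_*\nu$. For $x\in N$,
$$\mathcal Pf(xa_\lambda z)=\int_Nf(x\,\delta_\lambda m)\,d\nu_z(m).\tag{9}$$
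If $z$ ranges over a compact set $Z\subset X$, then $\nu_z\le C_Z\nu$. For $f\in C_c(N)$, dominated convergence therefore gives admissible convergence at every $x\in N$.

For general $f$ and any $h\in C_c(N)$, it follows that
$$\limsup_{\min\lambda_i\to\infty}\ \sup_{z\in Z}|\mathcal Pf(xa_\lambda z)-f(x)|\le C_Z\,\mathcal M(f-h)(x)+|f-h|(x),$$
where $\lambda\in\mathbb Z^r$. For each $t>0$, we can choose $h$ to make $\int\Phi_r(|f-h|/t)$ arbitrarily small. By Proposition 6, the left side vanishes almost everywhere. Exhausting $X$ by compact sets proves part 1.

### Sharpness

Let $U=\gamma([-1,1]^d)$. The sets $\delta_\lambda U$ decrease in each $\lambda_i$. Also $|\delta_\lambda U|=2^{-b\cdot\lambda}|U|$ for a vector $b$ of positive integers.

For each $i$, choose an index $l(i)$ with $X_{l(i)}\in\mathfrak n_{e_i}$. Let $U'\subset U$ be given by the conditions $|t_{l(i)}|>\frac12$ for all $i$. The sets $\delta_\lambda U'$, $\lambda\in\mathbb Z^r$, are pairwise disjoint.

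For a large integer $L$, put $E=\delta_{2L\mathbf 1}U$. Let $Y$ be the union of the sets $\delta_\lambda U'$ with
$$\lambda=2L\mathbf 1-n,\qquad n\in\mathbb N^r,\qquad L-b_r<b\cdot n\le L.$$
There are $\gtrsim L^{r-1}$ such $\lambda$, and all satisfy $\min\lambda_i\ge L$. Since $p\asymp1$ on $U$,
$$\nu(Y)\gtrsim L^{r-1}2^L\nu(E).$$
For such a $\lambda$ and $x\in\delta_\lambda U'$, the set $\delta_{-\lambda}(x^{-1}E)$ lies in $U^{-1}U$. With $o=eK$, formula (9) gives
$$\mathcal P\chi_E(xa_\lambda o)\gtrsim2^{-L}.\tag{10}$$

We now use random rotations, as in [S1]. Since $r\ge2$, we may assume that $\Psi(t)\ge t$. For each integer $j\ge1$, choose $L_j\ge j$ so large that $h_j=j2^{L_j}$ and the corresponding sets satisfy
$$\Psi(h_j)\,\nu(E_j)\le2^{-j}\nu(Y_j).$$
Choose independent Haar-distributed elements $k_{jl}\in K$, for $1\le l\le\lceil1/\nu(Y_j)\rceil$. By the second Borel–Cantelli lemma and Fubini's theorem, there is a choice for which almost every boundary point lies in infinitely many of the sets $k_{jl}Y_j$.

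Put $f=\sup_{j,l}h_j\chi_{k_{jl}E_j}$. Since $\sum_{j,l}\Psi(h_j)\nu(E_j)\le2$, almost every point lies in only finitely many of the sets $k_{jl}E_j$, and $\int\Psi(f)\,d\nu<\infty$.

Let $k_0\in K$, and suppose that $k_0P=k_{jl}xP$ with $x\in Y_j$. Then $k_{jl}x=k_0y$, with $y$ in the compact set $P\cap KU$. By (10), there is $\lambda$ with $\min\lambda_i\ge j$ and
$$\mathcal Pf\big(k_0a_\lambda\,(a_\lambda^{-1}ya_\lambda)o\big)\gtrsim j.$$
The points $(a_\lambda^{-1}ya_\lambda)o$ stay in a fixed compact set. So at almost every boundary point, $\mathcal Pf$ is unbounded along an admissible sequence. This proves part 2. ∎

## 7. Proof of Theorem C

Let the building have order $q\ge2$. Steger and Trojan [ST] consider a $\sigma$-finite space $(\Omega_0,\pi)$ with an increasing filtration $(\mathcal F_{i,j})_{(i,j)\in\mathbb Z^2}$, in which $\mathcal F_{i,j}$ is generated by atoms of measure $q^{-2(i+j)}$. Write $E_{i,j}$ for the conditional expectations, allowing an index to be $\infty$. The maximal function is $M^*f=\sup_{i,j}E_{i,j}|f|$.

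They prove that $M^*$ is bounded on $L^2$, and in [ST, §2] they establish the following identities.

- (a) $(E_{i,j+1}E_{i+1,j})^2=q^{-1}E_{i,j+1}E_{i+1,j}+(1-q^{-1})E_{i,j}$.
- (b) If $\lambda,\lambda',\lambda''$ lie in this order on a line $i+j=\text{const}$, then $E_{\lambda''}E_\lambda=E_{\lambda''}E_{\lambda'}E_\lambda$.
- (c) For $l,m\ge0$, $E_{i-l,j+l}E_{i+m,j}=E_{i-l,j+l}E_{i,j}$. The same holds with the coordinates exchanged.

We prove the escape estimate on an atom $R$ of $\mathcal F_{0,0}$. Other scales follow by shifting the indices and normalising $\pi$. Put $U_k=E_{k,0}$, $V_k=E_{0,k}$, $U=E_{\infty,0}$ and $V=E_{0,\infty}$.

**Smoothing.** By (c) and adjoints, $V_kU=V_kU_k=VU_k$. So $U$ maps $\mathcal F_{0,k}$-measurable functions to $\mathcal F_{k,0}$-measurable functions, and $V$ does the reverse. We claim that, for $k\ge1$,
$$\|(V_k-V_{k-1})U\|_{2\to2}=\|V_k(U_k-U_{k-1})\|_{2\to2}\le q^{-k/2}.\tag{11}$$

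By (a), the projections $Q_1=E_{i+1,j}-E_{i,j}$ and $Q_2=E_{i,j+1}-E_{i,j}$ satisfy $(Q_2Q_1)^2=q^{-1}Q_2Q_1$. Hence $\|Q_2Q_1\|\le q^{-1/2}$. Let $g$ be in the range of $U_k-U_{k-1}$, and put $g_l=E_{k-l,l}\,g$. By (b), $g_{l+1}=E_{k-l-1,l+1}\,g_l$. By (c), $E_{k-l-1,l}\,g_l=0$. So $\|g_{l+1}\|_2\le q^{-1/2}\|g_l\|_2$, which proves (11).

It follows that, for $Z\subset R$ and $0<t<1$,
$$\pi\{VU\chi_Z>t^2\}\lesssim t^{-5}\pi(Z)^{3/2}.\tag{12}$$
This is trivial unless $0<\pi(Z)\le t^2/2$. In that case, take the largest $m\ge0$ with $q^{2m}\pi(Z)\le t^2/2$. Then $V_mU\chi_Z\le t^2/2$, while (11) gives $\|(V-V_m)U\chi_Z\|_2^2\lesssim q^{-m}\pi(Z)$. Chebyshev's inequality gives (12).

**Escape.** Take $\varepsilon=1/200$, and define $D^1_k$ and $D^2_k$ by Lemma 2 for the filtrations $\mathcal F_{k,\infty}$ and $\mathcal F_{\infty,k}$. Assume that $\int_Rf\le q^4$. Let $\mu$ be the restriction of $f\,d\pi$ to $R\setminus(D^1_0\cup D^2_0)$.

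Let $Z\subset R$ belong to $\mathcal F_{0,k}$, and put $t=q^{-k/100}$. Define
$$Z'=\{U\chi_Z>t\}\in\mathcal F_{k,0},\qquad Z''=\{V\chi_{Z'}>t\}\in\mathcal F_{0,k}.$$
The measure $\mu$ is carried by the $\mathcal F_{\infty,k}$-measurable set where $E_{\infty,k}(1+f)\le2^{\varepsilon k}U(1+f)$. Hence
$$\mu(Z\setminus Z')\le2^{\varepsilon k}\int_{Z\setminus Z'}U(1+f)=2^{\varepsilon k}\int_{R\setminus Z'}(1+f)\,U\chi_Z\lesssim q^{-k/200}.$$
The same bound holds for $\mu(Z'\setminus Z'')$. Together with (12), this gives
$$\mu(Z)\le\mu(Z'')+Cq^{-k/200},\qquad\pi(Z'')\lesssim q^{k/20}\pi(Z)^{3/2}.$$

Suppose that $\pi(Z)\le q^{-k/2}$. Four applications of $Z\mapsto Z''$ produce a set of measure $O(q^{-17k/8})$. For large $k$ this set is empty, because the atoms of $\mathcal F_{0,k}$ have measure $q^{-2k}$. Thus $\mu(Z)\lesssim q^{-k/200}$.

Now let $W\subset R$, and put $v=VU\chi_W$ and $v_k=(V_k-V_{k-1})v$. By (11), the bound just proved applies to $Z=\{|v_k|>q^{-k/4}\}$. Also $V_{k_0}v\le q^{2k_0}\pi(W)$. Choose $k_0$ large and then $\eta$ small, as in Lemma 5. We obtain
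$$\pi(W)\le\eta\quad\Longrightarrow\quad\mu\{VU\chi_W>\tfrac12\}\le\tfrac14.\tag{13}$$

**Conclusion.** Let $0\le f\in L^1$. Put $M_1g=\sup_kE_{k,\infty}|g|$, $M_2g=\sup_kE_{\infty,k}|g|$ and $W=\{M_2M_1f>1/16\}$. Define $\Omega$ as in Section 5, with $E_\lambda$ in place of $\mathcal A_\lambda$. Doob's inequality supplies both (2) and Lemma 1. With Lemma 2, this gives $\pi(W)+\pi(\Omega)\lesssim\int\Phi_2(f)$.

If $M^*f(x)>1$ and $x\notin\Omega$, choose $\lambda$ with $E_\lambda f(x)>1\ge E_{\lambda-\mathbf 1}f(x)$. Normalise so that $\lambda=0$, and let $R$ be the atom containing $x$. Then $\int_Rf\le q^4$ and $\mu(R)\ge\frac12$. If $\pi(W\cap R)\le\eta$, then (13) gives the contradiction
$$\tfrac18\le\int f\,VU\chi_{R\setminus W}=\int_{R\setminus W}UVf\le\tfrac1{16}.$$
So $\{M^*f>1\}\subset\Omega\cup\{M^*\chi_W>\eta\}$, and the $L^2$ bound for $M^*$ proves the inequality.

For sharpness, let $f$ be the indicator of an atom of $\mathcal F_{0,0}$. For $0\le l\le L$, the atom of $\mathcal F_{-l,l-L}$ containing it has measure $q^{2L}$. Two of these atoms that are $m$ steps apart meet in measure $q^{2L-m}$ [ST, §2]. By the Cauchy–Schwarz inequality their union has measure $\gtrsim Lq^{2L}$, and $M^*f\ge q^{-2L}$ on this union. ∎
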